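# The moment polytope of arbitrarily many qudits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-body quantum marginal problem asks which local spectra occur for a pure state of $n$ particles with $d$ levels each. The answer is a moment polytope. It is the support of a semiclassical limit of tensor powers, and also the asymptotic support of the $n$-fold Kronecker coefficients. For qubits it has been known for every $n$ since 2003. For $d\ge3$ it has been computed one system at a time, by methods that work in a space of dimension $d^n$.

We show that for each $d$ a single finite list of inequalities solves the problem for all $n$. Each inequality singles out at most $10d^2$ particles, and the others enter through one explicit linear function of the sum of their spectra. Hence, for fixed $d$, exact membership can be decided with $O(n)$ arithmetic operations. For qutrits we determine the list: there are seven families, which give $n^3+n^2$ facets.

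## 1. Introduction

Let $G=\mathrm{GL}(d)^n$ act on $V=(\mathbb C^d)^{\otimes n}$, where $d\ge2$ and $n\ge3$. We call the tensor factors *parties*. A unit vector in $V$ has $n$ reduced density matrices, whose ordered spectra form a tuple $\lambda=(\lambda_1,\dots,\lambda_n)$. Let $\mathcal C_{n,d}$ be the set of all $n$-tuples of nonincreasing probability vectors in $\mathbb R^d$. The tuples that occur form a rational convex polytope $\Delta_{n,d}\subseteq\mathcal C_{n,d}$, the *moment polytope* of $V$ [Ne].

This polytope also governs tensor powers. Let $\Pi_{k,\nu}$ project onto the isotypic component of type $\nu$ in $V^{\otimes k}$. Franks and Walter [FW] showed that, for rational $\lambda$, the semiclassical limit
$$\limsup_{k\to\infty}\|\Pi_{k,k\lambda}v^{\otimes k}\|^{1/k}$$
is a capacity, that is, the value of an optimization problem over $G$. It is positive for some $v$ exactly when $\lambda\in\Delta_{n,d}$. By Schur–Weyl duality, this happens exactly when the Kronecker coefficient $\dim([k\lambda_1]\otimes\dots\otimes[k\lambda_n])^{S_k}$ is nonzero for some $k$. We determine how this condition depends on $n$.

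A *pattern* on $m\ge1$ parties is a tuple $h=(h_1,\dots,h_m)$ of vectors in $[0,1]^d$, each with smallest entry $0$. It gives the basis string $\omega\in[d]^m$ the *energy* $E(\omega)=\sum_ih_{i,\omega_i}$. Let $V_{\ge1}$ be the span of the strings of energy at least $1$. Let $\mathfrak n_-$ be the span of the lowering operators $L^i_{ab}$, $a<b$, which act as $|b\rangle\langle a|$ on party $i$. We call $h$ *transversal* if
$$\mathfrak n_-\psi+V_{\ge1}=(\mathbb C^d)^{\otimes m}\qquad\text{for some }\psi\in V_{\ge1}.$$
If $0=E_1\le E_2\le\cdots$ are the energies of all strings, with multiplicity, we define $\bar h\in[0,1]^d$ by
$$\bar h_1=0,\qquad \bar h_a=\max\{\tfrac12,\,1-E_{a-1}\}\quad(2\le a\le d).\tag{1.1}$$

**Theorem 1.1.** *A tuple $\lambda\in\mathcal C_{n,d}$ lies in $\Delta_{n,d}$ if and only if*
$$\sum_{r=1}^m\langle h_r,\lambda_{i_r}\rangle+\Big\langle\bar h,\sum_{j\notin\{i_1,\dots,i_m\}}\lambda_j\Big\rangle\ge1\tag{1.2}$$
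*for all transversal patterns $h$ on $m\le10d^2$ parties and all distinct $i_1,\dots,i_m\in[n]$. It suffices to take $h$ from a finite list that depends only on $d$ and can be computed in time $2^{\mathrm{poly}(d)}$.*

We call $\{i_1,\dots,i_m\}$ the *core* of the inequality. For $d=2$, the pattern $h_1=(1,0)$ has $\bar h=(0,1)$ and gives the polygon inequalities $\lambda_{i,2}\le\sum_{j\ne i}\lambda_{j,2}$ of [HSS, Br]. The theorem also covers parties of different dimensions, by padding with zeros, and mixed states of rank at most $d$, by adding a purifying party.

### 1.1. Qutrits

For $d=3$ we find the list explicitly. Write $\lambda_j=(x_j,y_j,z_j)$, and put $\alpha_j=y_j+z_j$ and $\beta_j=2y_j+z_j$.

**Theorem 1.2.** *A tuple $\lambda\in\mathcal C_{n,3}$ lies in $\Delta_{n,3}$ if and only if the following hold for all distinct $p,q,r\in[n]$. Each sum runs over the parties that do not appear elsewhere in that inequality.*
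$$\begin{aligned}
y_p+z_p&\le\textstyle\sum\alpha_j&&\text{(Q1)}\\
y_p&\le y_q+\textstyle\sum\alpha_j&&\text{(Q2)}\\
z_p&\le z_q+\textstyle\sum\alpha_j&&\text{(Q3)}\\
2y_p+z_p&\le\textstyle\sum\beta_j&&\text{(Q4)}\\
y_p+2z_p&\le y_q+2z_q+\textstyle\sum\beta_j&&\text{(Q5)}\\
x_p+2z_p&\le x_q+2z_q+\textstyle\sum\beta_j&&\text{(Q6)}\\
y_p+2z_p&\le x_q+2z_q+y_r+2z_r+\textstyle\sum\beta_j&&\text{(Q7)}
\end{aligned}$$
*Each of these $n^3+n^2$ inequalities defines a facet.*

For $n=3$ these are the 36 inequalities of Franz [Fr] and Higuchi [Hi]. So no new type of constraint appears beyond three qutrits. The proof needs no computer calculation.

### 1.2. Algorithms

Scaling algorithms decide approximate membership in a moment polytope in time polynomial in $\dim V$ and the inverse accuracy [BFG+]. Here $\dim V=d^n$, and exact membership requires high accuracy. Theorem 1.1 avoids both costs.

**Corollary 1.3.** *Membership of a rational tuple in $\Delta_{n,d}$ can be decided deterministically with $2^{\mathrm{poly}(d)}\,n$ arithmetic operations and comparisons. For fixed $d$, the problem is in $\mathsf P$.*

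When $d$ also grows, we show that many parties are no harder than three (Theorem 5.2). We do not obtain a polynomial dependence on $d$. We also do not decide null cone membership for a given vector, which is the problem that motivates [FW].

### 1.3. When the constraints disappear

The same method shows that constraints arise only when the state is close to pure at almost every party.

**Theorem 1.4.** *If $\lambda\in\mathcal C_{n,d}$ satisfies $\sum_i(1-\lambda_{i,1})\ge4\log_2d+8$, then $\lambda\in\Delta_{n,d}$.*

The threshold does not depend on $n$, and its order in $d$ is optimal.

### 1.4. Related work

Klyachko [Kl] described $\Delta_{n,d}$ by Schubert calculus, and Ressayre [Re] characterized the facets of general moment polytopes. We use the version of Ressayre's criterion due to Vergne and Walter [VW]. Transversality is a form of his dominance condition, and Lemma 2.1 is their argument. These criteria lead to algorithms for one format at a time [VW, BDR]. For three parties, membership is in $\mathsf{NP}\cap\mathsf{coNP}$ [BCMW], and Morelli [Mo] studies inequalities valid in all dimensions.

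For arbitrary $n$, some necessary conditions were known, including (Q1) [HSS, Hi, HZG]. Gross, Christandl and Walter [GCW] announced an explicit inner approximation that becomes more accurate as $n$ grows. Theorem 1.4 is a statement of that kind. To our knowledge, no finite description that is complete for all $n$ was known for any $d\ge3$.

### 1.5. Organization of the paper

Section 2 sets up a matrix attached to a pattern. Section 3 proves Theorem 1.1 by counting its rows and columns. Section 4 treats qutrits. Section 5 proves Corollary 1.3 and Theorem 1.4, and gives the reduction to three parties.

## 2. Patterns and basic properties

For a pattern $h$ on all $n$ parties, write $\langle h,\lambda\rangle=\sum_i\langle h_i,\lambda_i\rangle$.

**Lemma 2.1.** *If $h$ is transversal, then $\langle h,\lambda\rangle\ge1$ on $\Delta_{n,d}$.*

*Proof.* Let $N_-=\exp\mathfrak n_-$. The map $N_-\times V_{\ge1}\to V$ has surjective differential at $(1,\psi)$, so its image is Zariski dense.

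Let $\lambda\in\Delta_{n,d}$ be rational. By Mumford's description of the moment polytope [Ne], some $\mathrm{Sym}^k(V)$ contains a highest weight vector $u$ of weight $k\lambda$. The polynomial $v\mapsto\langle u,v^{\otimes k}\rangle$ is nonzero and $N_-$-invariant, so it does not vanish on $V_{\ge1}$. Hence there are $k$ strings of energy at least $1$ whose weights add up to $k\lambda$. Their total energy is $k\langle h,\lambda\rangle$, which is therefore at least $k$. Rational points are dense in $\Delta_{n,d}$. ∎

A *slot* is a pair $(i,a)$, and its energy is $h_{i,a}$. The *ground slot* $(i,g_i)$ is the first slot of party $i$ with energy $0$. Let $e_i$ be the least energy of the other slots of party $i$, and put
$$J=\{i:g_i>1\}.$$
An *inversion* is a triple $(i,a,b)$ with $a<b$ and $h_{i,a}>h_{i,b}$. Its *gap* is $h_{i,a}-h_{i,b}$, and its *target* is the slot $(i,b)$.

For $\psi\in V_{\ge1}$, let $T_\psi$ be the following matrix. Its *rows* are the strings of energy less than $1$, its *columns* are the inversions, and its entries are $\langle\omega|L^i_{ab}|\psi\rangle$. The other lowering operators preserve $V_{\ge1}$. So $h$ is transversal if and only if some $T_\psi$ has full row rank.

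We say that the column $(i,a,b)$ *meets* the row $\omega$ if $\omega_i=b$. Otherwise the corresponding entry is zero.

**Lemma 2.2.** *Let $h$ be transversal, and let $\lambda\in\mathcal C_{n,d}$ satisfy $\langle h,\lambda\rangle<1$.*

1. *Any set of rows is met by at least as many columns.*
2. *The ground slot of party $i$ is the target of $g_i-1$ inversions. Any other slot is the target of at most $d-2$. If $g_i=1$ and $b\ge2$, then $(i,b)$ is the target of at most $b-2$.*
3. *We have $\langle h_i,\lambda_i\rangle\ge e_i(1-\lambda_{i,1})$ for all $i$, and $\sum_{i\in J}e_i<2$.*

*Proof.* Part 1 follows from full row rank. For part 2, no inversion starts at a ground slot. So a slot $(i,b)$ with $b>g_i$ is the target of at most $b-2$ inversions, and one with $b<g_i$ of at most $b-1\le d-2$. For part 3, note that $\langle h_i,\lambda_i\rangle\ge e_i(1-\lambda_{i,g_i})$, and that $\lambda_{i,g_i}\le\frac12$ when $g_i>1$. ∎

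We use the following result [VW, Theorem 1.1]. Suppose the moment cone of a representation has maximal dimension. Then it is cut out of the positive Weyl chamber by the inequalities $(H,\cdot)\ge0$ that have two properties:

- the hyperplane $(H,\cdot)=0$ is spanned by weights;
- for some $\psi\in V(H=0)$, the map $X\mapsto X\psi$ is an isomorphism $\mathfrak n_-(H<0)\to V(H<0)$.

In our notation this reads as follows.

**Proposition 2.3.** *If $\lambda\in\mathcal C_{n,d}\setminus\Delta_{n,d}$, there is a pattern $h$ on $n$ parties with $\langle h,\lambda\rangle<1$ such that:*

- **(R1)** *$h$ is the only real array that vanishes on its ground slots and gives energy $1$ to every string of $h$-energy $1$.*
- **(R2)** *$T_\psi$ is square and invertible for some $\psi$ supported on strings of energy $1$. In particular, $h$ is transversal.*

*Proof.* Give two parties the same arbitrary spectrum and make the others pure. Such tuples lie in $\Delta_{n,d}$, and for $n\ge3$ they affinely span $\mathcal C_{n,d}$. So the cited theorem applies to $\mathrm{SU}(d)^n\times\mathrm U(1)$. It gives a violated inequality $\sum_i\langle H_i,\lambda_i\rangle\ge c$ with the two properties above.

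Shift each $H_i$ so that its smallest entry is $0$. Then $c>0$, since the inequality is violated. Put $h=H/c$. The second property is (R2).

Let $h'$ be another array as in (R1), with energy function $E'$. By the first property, $E'-1$ is a multiple of $E-1$. Evaluating at the string of ground slots shows that $E'=E$, so $h'=h$. Finally, an entry $h_{i,a}>1$ would occur in no string of energy $1$ and could be changed freely. So all entries are at most $1$. ∎

## 3. Proof of the main theorem

We first show that an inequality for a few parties extends to any number of parties.

**Proposition 3.1.** *If $h$ is transversal, then so is $(h_1,\dots,h_m,\bar h,\dots,\bar h)$, with any number of copies of $\bar h$.*

*Proof.* Let $\psi$ witness that $h$ is transversal. Let $\omega^1,\omega^2,\dots$ be the core strings, ordered so that $E(\omega^r)=E_r$. On the new parties, let $|\mathbf 1\rangle$ be the string with all letters $1$. Let $|b\rangle_j$ be the string with letter $b$ at party $j$ and letter $1$ elsewhere. Put
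$$\Psi=\psi\otimes|\mathbf 1\rangle+\sum_j\sum_{r=1}^{d-1}|\omega^r\rangle\otimes|r+1\rangle_j .$$
By (1.1) we have $E_r+\bar h_{r+1}\ge1$, so $\Psi\in V_{\ge1}$.

A string in which two new parties have letters other than $1$ has energy at least $1$. So every row has the form $|\omega^r\rangle\otimes|\mathbf 1\rangle$, or the form $|\omega^r\rangle\otimes|b\rangle_j$ with $b\ge2$.

For a row of the second form, $E_r<1-\bar h_b\le E_{b-1}$. Thus $r+1<b$, and
$$L^j_{r+1,b}\Psi=|\omega^r\rangle\otimes|b\rangle_j .$$
So $\mathfrak n_-\Psi$ contains all rows of the second form. Modulo these rows and $V_{\ge1}$, a lowering operator $X$ on the core sends $\Psi$ to $X\psi\otimes|\mathbf 1\rangle$. These vectors give all rows of the first form, by the choice of $\psi$. ∎

The next proposition is the converse. The idea is that pairs of cheap slots produce quadratically many rows, while only linearly many columns meet them.

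**Proposition 3.2.** *Let $h$ be a transversal pattern on $n$ parties with $\langle h,\lambda\rangle<1$ for some $\lambda\in\mathcal C_{n,d}$. Then there is a nonempty set $C$ of at most $10d^2$ parties such that the restriction $h_C$ is transversal, and $h_j\ge\overline{h_C}$ entrywise for all $j\notin C$.*

*Proof.* Call a slot *low* if it is not a ground slot and has energy less than $\frac12$. Let $k$ be the number of low slots. Let $C_0$ consist of $J$ and the parties that have a low slot.

The string of ground slots is a row, so some column meets it. Hence $J\neq\emptyset$. By Lemma 2.2(3), at most three parties in $J$ have $e_i\ge\frac12$. Hence $|C_0|\le k+3$.

*Bounding the low slots.* Call a column *low* if its target is a ground slot or a low slot. By Lemma 2.2(2), the number $L$ of low columns satisfies
$$L\le k(d-2)+(k+3)(d-1).\tag{3.1}$$
Consider the strings that use at most two low slots, and ground slots otherwise. They are rows, and only low columns meet them. Each low slot can be paired with at least $k-d+1$ low slots of other parties. So Lemma 2.2(1) gives
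$$1+k+\tfrac12k(k-d+1)\le L.$$
Together with (3.1), this yields $k(k-5d+9)\le6d-8$. Hence $k\le5d-1$ and $L\le10d^2-14d$.

*Bounding the exceptions.* Let $\bar h$, $E_r$ and $\omega^r$ refer to the pattern $h_{C_0}$. A party $j\notin C_0$ has $h_{j,1}=0$, and $h_{j,b}\ge\frac12$ for $b\ge2$. Call it *exceptional* if $h_{j,b}<\bar h_b$ for some $b$, and fix one such $b=b_j$. Then $\bar h_{b_j}=1-E_{b_j-1}$, so
$$E_{b_j-1}<1-h_{j,b_j}\le\tfrac12 .$$
Therefore the $b_j-1$ strings $|\omega^r\rangle\otimes|b_j\rangle_j$ with $r\le b_j-1$ are rows. Away from party $j$, they use only ground slots and low slots. So they are met only by low columns and by the at most $b_j-2$ columns with target $(j,b_j)$.

Let $X$ be the set of exceptional parties. Applying Lemma 2.2(1) to all these rows at once gives
$$\sum_{j\in X}(b_j-1)\le L+\sum_{j\in X}(b_j-2).$$
Thus $|X|\le L$.

*The core.* Put $C=C_0\cup X$. Then $|C|\le k+3+L\le10d^2$. Adding the parties in $X$ does not change the energies below $\frac12$, or their multiplicities. So $\overline{h_C}=\bar h$, and $h_j\ge\overline{h_C}$ for all $j\notin C$.

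Finally, apply $\langle\mathbf 1|$ on the parties outside $C$ to the identity $\mathfrak n_-\psi+V_{\ge1}=V$. This map annihilates the images of the lowering operators outside $C$, and it commutes with those inside $C$. It sends $V_{\ge1}$ into the corresponding space for $h_C$. So $h_C$ is transversal. ∎

*Proof of Theorem 1.1.* The inequalities (1.2) hold on $\Delta_{n,d}$ by Proposition 3.1 and Lemma 2.1. If $\lambda\notin\Delta_{n,d}$, take $h$ from Proposition 2.3 and $C$ from Proposition 3.2. The left-hand side of (1.2) for $h_C$ is at most $\langle h,\lambda\rangle<1$.

It remains to pass to a finite list. Fix $m$, and subdivide the cube $[0,1]^{md}$ by the hyperplanes $E(\omega)=1$, $E(\omega)=\frac12$ and $E(\omega)=E(\omega')$. Let $h$ be transversal, and let $F$ be the closed cell that contains $h$ in its relative interior.

Every $h'\in F$ is a pattern, since the zero entries of $h$ remain zero. Its space $V_{\ge1}$ contains that of $h$, so $h'$ is transversal. Moreover, $h'\mapsto\overline{h'}$ is affine on $F$. So (1.2) for $h$ is a convex combination of the inequalities for the vertices of $F$.

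By Cramer's rule, the entries of a vertex have a common denominator at most $2(md)!$. There are $2^{\mathrm{poly}(d)}$ such patterns. For each of them we list the rows, and reject if there are more rows than columns. Otherwise $T_\psi$ has size $\mathrm{poly}(d)$, and each entry is zero or a coordinate of $\psi$. We then test transversality by expanding the maximal minors. ∎

## 4. Specialization to qutrits

Let $d=3$. We write a vector $h_i$ with entries in $\{0,\frac12,1\}$ as the word formed by the entries of $2h_i$. For example, $[210]$ means $(1,\frac12,0)$.

### 4.1. Necessity

The table lists a core pattern for each inequality, with parties in the order $p,q,r$. It also gives a vector $\psi$ of energy $1$, and lowering operators whose values at $\psi$ form a basis of the span of the rows.

| | Core | $\psi$ | Rows | Operators |
|---|---|---|---|---|
| Q1 | $[200]$ | $\vert1\rangle$ | $2,3$ | $L^p_{12},L^p_{13}$ |
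| Q2 | $[202][020]$ | $\vert11\rangle+\vert22\rangle$ | $21,23$ | $L^p_{12},L^q_{23}$ |
| Q3 | $[220][002]$ | $\vert11\rangle+\vert22\rangle$ | $31,32$ | $L^p_{13},L^p_{23}$ |
| Q4 | $[201]$ | $\vert1\rangle$ | $2,3$ | $L^p_{12},L^p_{13}$ |
| Q5 | $[210][012]$ | $\vert11\rangle+\vert22\rangle$ | $21,31,32$ | $L^p_{12},L^p_{13},L^p_{23}$ |
| Q6 | $[120][102]$ | $\vert11\rangle+\vert22\rangle$ | $31,32,12$ | $L^p_{13},L^p_{23},L^q_{12}$ |
| Q7 | $[210][102][012]$ | $\vert121\rangle+\vert211\rangle+\vert312\rangle$ | $221,321,311,322$ | $L^p_{12},L^p_{13},L^p_{23},L^q_{12}$ |

So these patterns are transversal. We have $\bar h=[022]$ in the first three cases and $\bar h=[021]$ in the last four. Using $x_i+y_i+z_i=1$, inequality (1.2) becomes (Q1)–(Q7).

### 4.2. Half-integrality

Fix $\lambda\in\mathcal C_{n,3}\setminus\Delta_{n,3}$, and take $h$ from Proposition 2.3. The *deficit* of a row $\omega$ is $1-E(\omega)$. In (R2), a column of gap $\delta$ has nonzero entries only in rows of deficit $\delta$. So $T_\psi$ is block diagonal with square invertible blocks, and
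$$\text{the gaps and the deficits agree as multisets.}\tag{4.1}$$

Define the *cost* of party $i$ by
$$c_i=\min\{3h_{i,1},\ \tfrac32(h_{i,1}+h_{i,2}),\ h_{i,1}+h_{i,2}+h_{i,3}\}.$$
Each $\lambda_i$ is a convex combination of $(1,0,0)$, $(\frac12,\frac12,0)$ and $(\frac13,\frac13,\frac13)$. Hence $c_i\le3\langle h_i,\lambda_i\rangle$, and
$$\sum_ic_i<3.\tag{4.2}$$

Let $a_i\le b_i$ be the energies of the two non-ground slots of party $i$. Call a row *multiple* if it uses at least two non-ground slots. Let $M$ be the number of multiple rows, and let $\Sigma$ be their total deficit.

**Lemma 4.1.** $\Sigma+2\sum_i(1-b_i)<2$.

*Proof.* Let $\gamma_i$ be the sum of the gaps of party $i$. There are six arrangements of the entries.

| $h_i$ | $(0,a,b)$ | $(0,b,a)$ | $(a,0,b)$ | $(a,b,0)$ | $(b,0,a)$ | $(b,a,0)$ |
|---|---|---|---|---|---|---|
| $\gamma_i$ | $0$ | $b-a$ | $a$ | $a+b$ | $2b-a$ | $2b$ |
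| $c_i$ | $0$ | $0$ | $\frac32a$ | $\min\{3a,a+b\}$ | $\min\{\frac32b,a+b\}$ | $a+b$ |

In each case $\gamma_i\le c_i+b_i-a_i$. Summing the two multisets in (4.1) gives
$$\sum_i\gamma_i=1+\sum_i(2-a_i-b_i)+\Sigma .$$
Hence $1+\Sigma\le\sum_ic_i-2\sum_i(1-b_i)$, and (4.2) gives the claim. ∎

**Lemma 4.2.** *All entries of $h$ lie in $\{0,\frac12,1\}$.*

*Proof.* We show that every string of energy $1$ uses at most two slots of positive energy. This suffices. Indeed, let $\varphi(t)=\operatorname{sgn}(\frac12-t)$ for $0<t<1$, and $\varphi(0)=\varphi(1)=0$. Then the array $h+\varphi(h)$ satisfies the conditions in (R1), so $\varphi(h)=0$.

Suppose that a string of energy $1$ uses $r\ge3$ slots of positive energy. Keeping two of them, and putting all other parties in their ground slots, gives $\binom r2$ multiple rows. Their total deficit is $\binom r2-(r-1)$. By Lemma 4.1, $r=3$. Let $\xi\le\eta\le\zeta$ be the three energies, and let $X,Y,Z$ be their parties. We have $M\ge3$ and $\Sigma\ge1$, so
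$$\sum_i(1-b_i)<\tfrac12.\tag{4.3}$$

A non-ground slot of energy $0$ could be paired with at least two of these three slots. That would give two further multiple rows, of total deficit more than $1$, contradicting Lemma 4.1. So all $a_i$ are positive, and exactly one string has energy $0$. By (4.1), exactly one inversion has gap $1$. Its party $P$ has
$$h_P\in\{(a,1,0),\ (1,0,a),\ (1,a,0),\ (1,0,1)\},\qquad0<a<1.$$

Let $s_i$ be the number of inversions of party $i$, minus the number of its non-ground slots of energy less than $1$. Counting the two multisets in (4.1) gives $\sum_is_i=1+M$. We have $s_P\le2$, with equality only for $(1,a,0)$. For $i\ne P$ we have $s_i\le0$, unless $h_i=(b,a,0)$ with $0<a<b<1$. We call such a party *reversed*. It has $s_i=1$ and $c_i=a_i+b_i$. If $f$ parties are reversed, then
$$4\le1+M\le f+s_P.\tag{4.4}$$

By (4.3), the reversed parties have $\sum b_i>f-\frac12$. So (4.2) gives $f\le3$. Suppose $f=3$. Then $c_P+\sum_{\text{reversed}}a_i<\frac12$. This forces $h_P=(a,1,0)$ with $a<\frac12$, and $a_i<\frac12$ for all three reversed parties. Pairs of these four slots give $M\ge6$, contradicting (4.4). Therefore $f=2$, $h_P=(1,a,0)$ and $M=3$.

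So the three pairs above are the only multiple rows. Hence every non-ground slot outside party $X$, apart from the chosen slots of $Y$ and $Z$, has energy at least $1-\xi$. The remaining non-ground slot of $X$ has energy at least $1-\eta$. It follows that
$$a_X+b_X\ge1-\eta+\xi,\qquad a_i+b_i\ge1\ \text{ and }\ a_i\ge\eta\quad\text{for }i\ne X.$$
If $X$ is not reversed, then $P$ and both reversed parties each cost at least $1$. If $X$ is reversed, their total cost is at least $(1+\eta)+(1-\eta+\xi)+1>3$. Both cases contradict (4.2). ∎

### 4.3. Sufficiency

By Lemma 4.1, the word $[000]$ does not occur. For the other words, let $u$ be the number of inversions of gap $1$. Let $v$ and $w$ count the inversions from energy $1$ to $\frac12$, and from $\frac12$ to $0$, respectively.

| Word | $c$ | $u$ | $v$ | $w$ | Word | $c$ | $u$ | $v$ | $w$ |
|---|---|---|---|---|---|---|---|---|---|
| $[022]$ | 0 | 0 | 0 | 0 | $[011]$ | 0 | 0 | 0 | 0 |
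| $[021]$ | 0 | 0 | 1 | 0 | $[101]$ | 3/4 | 0 | 0 | 1 |
| $[012]$ | 0 | 0 | 0 | 0 | $[110]$ | 1 | 0 | 0 | 2 |
| $[102]$ | 3/4 | 0 | 0 | 1 | $[002]$ | 0 | 0 | 0 | 0 |
| $[202]$ | 3/2 | 1 | 0 | 0 | $[020]$ | 0 | 1 | 0 | 0 |
| $[120]$ | 3/2 | 1 | 0 | 1 | $[200]$ | 1 | 2 | 0 | 0 |
| $[201]$ | 3/2 | 1 | 1 | 0 | $[001]$ | 0 | 0 | 0 | 0 |
| $[210]$ | 3/2 | 1 | 1 | 1 | $[010]$ | 0 | 0 | 0 | 1 |
| $[220]$ | 2 | 2 | 0 | 0 | $[100]$ | 1/2 | 0 | 0 | 2 |

Call a party *degenerate* if its word has two zeros, and let $t$ be the number of such parties. Then $\Sigma\ge\binom t2$, so $t\le2$.

A *half slot* is a slot of energy $\frac12$. Let $\rho_i$ be the number of rows that use a half slot of party $i$. Each half slot contributes $2^t$ rows, or $2^{t-1}$ if its party is degenerate. We call $v_i+w_i-\rho_i$ the *balance* of party $i$. The two blocks of $T_\psi$ give:

- **(A)** $\sum_iu_i=2^t$.
- **(B)** The balances add up to $0$.
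- **(C)** $\rho_i\le v_i+\sum_{j\ne i}w_j$ for every $i$.

Here (C) holds because these are the only columns of gap $\frac12$ that meet the rows counted by $\rho_i$.

*Case $t=0$.* By (A), exactly one party $P$ has $u>0$, and its word is $[202]$, $[120]$, $[201]$ or $[210]$. By (4.2), at most one further party $Q$ has positive cost.

If $Q$ exists, its word is $[102]$, $[101]$ or $[110]$, and (C) gives $\rho_Q\le w_P\le1$. So $Q$ is $[102]$, and $P$ is $[120]$ or $[210]$. If $Q$ does not exist, (C) excludes $[120]$ for $P$.

Among the words still possible, the balance is $1$ for $[210]$, $-1$ for $[012]$, $-2$ for $[011]$, and $0$ otherwise. By (B), the word $[011]$ is absent. The word $[012]$ occurs once if $P$ is $[210]$, and is absent otherwise. Apart from copies of $[021]$ and $[022]$, the pattern is therefore one of
$$[201],\quad[202],\quad[210][012],\quad[120][102],\quad[210][102][012].$$
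In each case it is entrywise at least the pattern of one of (Q4)–(Q7). So $\lambda$ violates that inequality.

*Case $t\ge1$.* We first show that there are no half slots. Suppose otherwise. A party with a half slot has $\rho_i>v_i$, so by (C) another party has $w>0$. That party also has a half slot, so at least two parties have $w>0$.

If $t=2$, then $\Sigma\ge1$, and Lemma 4.1 gives $b_i=1$ for all $i$. Every party with a half slot is then nondegenerate and has negative balance. This contradicts (B).

If $t=1$, a nondegenerate party with a half slot has negative balance, unless it is $[210]$, which has balance $0$. Let $D$ be the degenerate party.

- Suppose $D$ has no half slot. By (B), the two parties with $w>0$ are both $[210]$. This contradicts (4.2).
- Suppose $D$ has a half slot. Then $u_D=0$, so (A) and (4.2) force a party $[220]$. Some nondegenerate party has $w>0$. Its cost is at least $\frac34$ and less than $1$, so its balance is negative. By (B), $D$ is $[100]$. The total cost is then at least $2+\frac34+\frac12$, contradicting (4.2).

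So all entries of $h$ are $0$ or $1$. By (4.2), at most one party is $[202]$ or $[220]$. Apart from copies of $[022]$, conditions (A) and (4.2) leave the following patterns:
$$\begin{aligned}
t=1:&\quad[200],\quad[202][020],\quad[220][002];\\
t=2:&\quad[200][200],\quad[220][020][020],\quad[202][200][020].
\end{aligned}$$
The first three give (Q1)–(Q3). The fourth contradicts Lemma 2.1, since its inequality fails for a maximally entangled pair with all other parties pure. The last two give
$$z_p\le y_q+y_r+\sum\alpha_j,\qquad y_p\le x_q+y_r+\sum\alpha_j .$$
The first of these follows from (Q5), because
$$3z_p\le y_p+2z_p\le y_q+2z_q+\beta_r+\sum\beta_j\le3\Big(y_q+y_r+\sum\alpha_j\Big).$$
The second follows from (Q7) with $p$ and $q$ exchanged, which can be rewritten as the middle inequality in
$$3y_p\le x_p+2y_p\le2x_q+y_q+y_r+2z_r+\sum\beta_j\le3\Big(x_q+y_r+\sum\alpha_j\Big).$$
In every case $\lambda$ violates one of (Q1)–(Q7). This proves sufficiency.

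### 4.4. Irredundancy

The list has $2n+4n(n-1)+n(n-1)(n-2)=n^3+n^2$ members. For $n=3$, each defines a facet [Hi, Proposition 1]. An inequality of the form $\langle h,\lambda\rangle\ge1$, with all $\min_ah_{i,a}=0$, determines $h$. So these facets are distinct.

For larger $n$, fix an inequality and three parties containing its core. Making all other parties pure gives a copy of $\Delta_{3,3}$. If the inequality were redundant, another member of the list would restrict to the same facet of $\Delta_{3,3}$. That member must have a pure party in its core. Let $\sigma$ be the sum of the first digits of the words of its pure core parties.

- If $\sigma\ge2$, the restriction is trivial.
- If $\sigma=1$, the restriction has a coefficient equal to $2$ after normalization.
- If $\sigma=0$, the remaining core is $[202]$, $[220]$, $[210]$ or $[210][102]$.

None of these restrictions is in the list for $n=3$. This completes the proof of Theorem 1.2. ∎

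## 5. Applications

### 5.1. Exact membership

*Proof of Corollary 1.3.* Compute the list from Theorem 1.1. For each pattern in it, the left-hand side of (1.2) equals
$$\sum_{j=1}^n\langle\bar h,\lambda_j\rangle+\sum_{r=1}^m\langle h_r-\bar h,\lambda_{i_r}\rangle .$$
To minimize over distinct $i_1,\dots,i_m$, it suffices to keep, for each $r$, the $m$ parties with the smallest values of $\langle h_r-\bar h,\lambda_j\rangle$. Indeed, at least one of them is always unused by the other $m-1$ indices. We then try at most $m^m$ choices. All numbers that occur have polynomial bit size. ∎

The same algorithm decides whether some stretching of an $n$-fold Kronecker coefficient is nonzero, for partitions with at most $d$ rows given in binary.

### 5.2. The threshold

*Proof of Theorem 1.4.* Let $\lambda\notin\Delta_{n,d}$, and take $h$ from Proposition 2.3. Put $t=\lceil2\log_2d\rceil+3$. Since $2^t\ge8d^2$ and $t\le2d+2$, we have $2^t/t>4(d-1)$.

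Let $S=\{i:e_i<1/t\}$ and $s=|S|$, and suppose $s\ge t$. For each $i\in S$, fix a non-ground slot of energy $e_i$. Using at most $t$ of these slots, and ground slots otherwise, gives
$$\sum_{r\le t}\binom sr\ge\frac{s\,2^t}t$$
rows. This bound is an equality at $s=t$, and the left-hand side grows by at least $2^t-1$ when $s$ increases by one.

By Lemma 2.2(3), $|J\setminus S|<2t$. So at most $2(d-1)s+2t(d-1)\le4(d-1)s$ columns meet these rows. This contradicts Lemma 2.2(1), so $s<t$. By Lemma 2.2(3) again,
$$\sum_i(1-\lambda_{i,1})\le s+t\,\langle h,\lambda\rangle<2t\le4\log_2d+8.\qquad∎$$

**Example 5.1.** Take one uniform spectrum of rank $d$ and $\lceil\log_2d\rceil-1$ uniform spectra of rank $2$, and make the other parties pure. The first rank exceeds the product of the others, so this tuple is not in $\Delta_{n,d}$. It has $\sum_i(1-\lambda_{i,1})\ge\frac12\log_2d$. So the threshold is optimal up to a constant factor.

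### 5.3. Reduction to three parties

The following description has size polynomial in both $n$ and $d$. It combines Carathéodory's theorem with the standard construction of matrix product states.

**Theorem 5.2.** *Let $D=nd^2$, and pad spectra with zeros to length $D$. A tuple $\lambda\in\mathcal C_{n,d}$ lies in $\Delta_{n,d}$ if and only if there are $\nu_0,\dots,\nu_n\in\mathbb R^D$ with*
$$\nu_0=\nu_n=(1,0,\dots,0),\qquad(\nu_{i-1},\lambda_i,\nu_i)\in\Delta_{3,D}\quad(1\le i\le n).$$

*Proof.* Let $\psi$ have spectra $\lambda$. Take its Schmidt decomposition $\sum_r\sqrt{p_r}\,|l_r\rangle|m_r\rangle$ across the cut after party $i$. All one-body marginals are linear in $p$, and together they range over an affine space of dimension $n(d^2-1)$. By Carathéodory's theorem, we can replace $p$ by a probability vector supported on at most $D$ of the same indices, without changing any marginal.

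This replacement applies an operator to the parties after the cut. So it does not increase the Schmidt ranks at earlier cuts. Carry it out for $i=1,\dots,n-1$ in turn, and let $\nu_i$ be the final Schmidt spectrum at cut $i$. Grouping the parties before $i$, and those after $i$, shows that $(\nu_{i-1},\lambda_i,\nu_i)\in\Delta_{3,D}$.

Conversely, suppose we have built a pure state of the first $i-1$ parties and an auxiliary system, with spectra $\lambda_1,\dots,\lambda_{i-1},\nu_{i-1}$. Take a state in $\mathbb C^D\otimes\mathbb C^d\otimes\mathbb C^D$ with spectra $(\nu_{i-1},\lambda_i,\nu_i)$. Its joint marginal on the last two factors has nonzero spectrum $\nu_{i-1}$. So an isometry on the support of the auxiliary marginal carries that marginal to this joint one. Applying it gives spectra $\lambda_1,\dots,\lambda_i,\nu_i$. After the last step the auxiliary system is pure and can be discarded. ∎

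Consequently, membership in $\Delta_{n,d}$ reduces to membership in $\Delta_{3,D}$ in time polynomial in $n$, $d$ and the bit size. Indeed, $\Delta_{3,D}$ is full-dimensional in its affine space, and (R1) shows that its facets have polynomial bit size. Averaging an affinely spanning set of the tuples used in Proposition 2.3 gives an explicit interior point. So a membership oracle yields a separation oracle, and the ellipsoid method decides the system in Theorem 5.2 [GLS, Sections 4.3, 6.3 and 6.4].

Two questions remain. What is the smallest core size that suffices in Theorem 1.1? It is $1$ for qubits and $3$ for qutrits, and we only know the bound $10d^2$ in general. And does some stretching factor, depending on $d$ but not on $n$, make every Kronecker coefficient in the asymptotic support nonzero?
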